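\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\qed}{\hfill\rule{1.1ex}{1.1ex}\medbreak}
\newenvironment{proof}{\medskip\noindent{\it Proof:\/} }{\qed}
\newcommand{\BP}{{\mathbb P}}
\newcommand{\BE}{{\mathbb E}}
\newcommand{\BZ}{{\mathbb Z}}
\newcommand{\BR}{{\mathbb R}}
\newcommand{\bx}{{\bf x}}
\newcommand{\VV}{{\cal V}}
\newcommand{\Vol}{\mathrm{Vol}}
\newcommand{\ep}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\sg}{\sigma}

\title{Turning points of the six-vertex model in arbitrary domains, without monotonicity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For all six-vertex weights with $\Delta<1$, the paths near a domain-wall side of an arbitrary domain fluctuate on the scale $\sqrt N$ as the GUE-minor process, with non-random centre and variance. The law of the paths along a line is the product of a weighted volume and an outer factor. That factor is no longer a determinant, but it satisfies an inequality which takes the place of the Fay identity. The variance is shown to be positive for $\Delta<2ab/(a^2+b^2)$, and thus for all weights with $a=b$.
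\end{abstract}

\section{The GUE-minor process and main result}

The disordered region of a large random tiling touches a straight side of its domain at a {\em turning point}. Johansson and Nordenstam \cite{JN} and Okounkov and Reshetikhin \cite{OR} found there the eigenvalues of the minors of a GUE matrix, and predicted that this behaviour is universal. For lozenge tilings of general domains the prediction was proved by Aggarwal and Gorin \cite{AG}.

The six-vertex model, with weights $a,b,c>0$ and
$$\Delta=\frac{a^2+b^2-c^2}{2ab},$$
is determinantal only at $\Delta=0$. For the square with domain-wall boundary conditions, the GUE-minor process was obtained at $\Delta=0$ in \cite{JN}, at $a=b=c$ in \cite{GP,Gor}, and for all $\Delta<1$ by Gorin and Liechty \cite{GL}. These proofs rest on exact formulas for the square. Some other solvable boundary conditions, with $\Delta>1$, are treated in \cite{Dim,DR}. Gorin and Nicoletti \cite[\S1.3]{GN} conjectured that for $\Delta<1$ the limit persists under much more general boundary conditions; see also the introduction of \cite{AG}.

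In a general domain the rest of the configuration could move the turning point at random. Ruling this out is the main step of \cite{AG}, where it is done with dimer methods. For $c<\max(a,b)$ one does not even have monotonicity in the boundary conditions, on which the uniqueness theory for limit shapes in \cite{LT} is built. The limit shape of the square itself has been announced in \cite{Buf} only for $\Delta\le 1/2$. The purpose of this paper is to prove the analogue of the theorem of \cite{AG} in the whole range $\Delta<1$.

Adler and van Moerbeke \cite{AvM} write the law of the tiles along lines as a boundary factor times the volume of a polytope of interlacing points, and they carry out the computation with a Fay identity for determinants. We use the same factorization. We then show that a three-term inequality for the boundary factor, in place of the identity, is enough to determine the limit.

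A configuration consists of up-right paths on $\BZ^2$ which may share vertices but not edges. A vertex has weight $a$ if none or all of its edges are occupied, $b$ if a single path goes straight through it, and $c$ if a single path turns there. A {\em domain} $\Omega$ is a finite set of vertices, with prescribed states on the edges leaving it, which admits a configuration. Probabilities are proportional to the product of the weights.

We say that $\Omega$ has a {\em wall of size $(L,N)$} if it contains the rectangle $R=\{1,\dots,L\}\times\{1,\dots,N\}$ and the edges leaving $R$ to the left, to the right and downwards are boundary edges, those on the left being occupied and the others empty. For $k\le N$, exactly $k$ vertical edges going up from row $k$ are then occupied. We call them the {\em dots on line $k$}. Their positions $\bx^{(k)}=(x^{(k)}_1>\dots>x^{(k)}_k)$ interlace:
\begin{equation}\label{inter}
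x^{(k+1)}_{i+1}\le x^{(k)}_i\le x^{(k+1)}_i .
\end{equation}

Write $\Delta_k(\bx)=\prod_{i<j}|x_i-x_j|$. The {\em GUE-minor process} $\xi=(\xi^{(k)}_i)$ consists of the decreasingly ordered eigenvalues of the $k\times k$ corners of a GUE matrix. It is normalized so that $\xi^{(k)}$ has density proportional to $\Delta_k(\bx)^2e^{-|\bx|^2/2}$. Matrices and polytopes are linked by the following known result.

\begin{proposition}\label{Bar} {\rm (Baryshnikov \cite{Bar})}
Let $\la_1\ge\dots\ge\la_n$ and let $U$ be a Haar unitary matrix. The array $Y^\la$ of eigenvalues of the corners of $U\,{\rm diag}(\la)\,U^*$ is uniform on the polytope (\ref{inter}) with top line $\la$. For distinct $\la_i$, this polytope has volume $\Delta_n(\la)/\prod_{j<n}j!$.
\end{proposition}

When some $\la_i$ coincide, the polytope has lower dimension and uniformity follows by continuity. Here is our result.

\begin{theorem}\label{main}
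Fix $a,b,c>0$ with $\Delta<1$, and $\kappa\ge1$. Let $\Omega_N$ be any domains with walls of size $(L_N,N)$, where $L_N\le\kappa N$. If $\Delta<-1$, assume that they are simply connected.

\smallskip\noindent
{\rm (i)} There are non-random numbers $m_N$ and $0\le\sg_N\le C$ such that, for every bounded continuous function $\varphi$ of finitely many coordinates,
\begin{equation}\label{conv}
\BE\,\varphi\Bigl(\Bigl(\frac{x^{(k)}_i-m_N}{\sqrt N}\Bigr)_{i\le k}\Bigr)-\BE\,\varphi(\sg_N\xi)\longrightarrow0 .
\end{equation}
This remains true, in probability, when the first expectation is conditioned on the configuration outside $R$.

\smallskip\noindent
{\rm (ii)} If $\Delta<2ab/(a^2+b^2)$, then $\sg_N\ge1/C$ for large $N$. Thus $(x^{(k)}_i-m_N)/(\sg_N\sqrt N)$ converges to the GUE-minor process.
\end{theorem}

Throughout, $C$ and the constants in $O(\cdot)$ depend only on $a,b,c,\kappa$. For $a=b$ the condition in (ii) holds for every $c>0$. This gives a statement about {\em monotone triangles}, that is, integer arrays (\ref{inter}) with strictly decreasing lines.

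\begin{corollary}\label{cor}
Fix $t>0$. Take monotone triangles with an arbitrary prescribed $N$th line in $[1,\kappa N]$, with a weight $t$ for each entry lying strictly between its two neighbours on the next line. After a non-random shift, and a non-random scaling of exact order $\sqrt N$, they converge to the GUE-minor process.
\end{corollary}

\noindent{\em\underline{Remark 1}:} As in \cite{AG}, part (i) allows $\sg_N\to0$. For $a\ne b$ and $2ab/(a^2+b^2)\le\Delta<1$, we have not excluded this degeneration. It does not occur for the square \cite{GL}. The other parts of the conjecture in \cite{GN}, which concern Tracy--Widom laws, are not addressed here.

\medbreak
\noindent{\em\underline{Remark 2}:} For $-1\le\Delta<1$ the proof uses neither planarity nor homogeneity outside $R$. That part of $\Omega_N$ may be any four-valent graph, of any size, with weights varying from vertex to vertex subject to $|a-b|\le c\le a+b$.

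\section{Some background on the six-vertex model}

We normalize $a=1$ and drop the index from $\Omega_N$ and $L_N$. Note that $N\le L\le\kappa N$.

Consider the first $n$ rows of $R$. Let $e_1$ count the equalities $x^{(k)}_i=x^{(k+1)}_i$ with $k<n$; these are the vertical $b$-vertices. Let $e_2$ count the equalities $x^{(k)}_i=x^{(k+1)}_{i+1}$; these are the fully occupied vertices. Counting occupied half-edges shows that there are $n^2-2e_1-2e_2$ vertices of type $c$, and that
\begin{equation}\label{bcount}
\#\{\mbox{horizontal }b\}-\#\{\mbox{vertical }b\}=\ell(\bx^{(n)}):=\sum_ix^{(n)}_i-\tfrac12n(n+1).
\end{equation}
This gives the {\em Gibbs property}: given line $n$ and everything beyond it, the lower lines form a monotone triangle with probability proportional to $(b/c)^{2e_1}(1/c)^{2e_2}$. Let $\VV_n(\bx)$ be the sum of these weights over the triangles with top line $\bx$. Then
\begin{equation}\label{fact}
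\BP(\bx^{(n)}=\bx)=D_n(\bx)\,\VV_n(\bx),\qquad D_n(\bx)=\mbox{const}\cdot b^{\sum x_i}\,Z^{\rm out}_n(\bx).
\end{equation}
Here $Z_n^{\rm out}(\bx)$ is the partition function of $\Omega$ without the first $n$ rows of $R$, with paths entering at $\bx$. We call $D_n$ the {\em outer factor}.

Write $b=e^\tau$ and $c=c(\tau)=(1+e^{2\tau}-2\Delta e^\tau)^{1/2}$. At fixed $\Delta$ one has
\begin{equation}\label{theta}
\theta:=\frac{d\log c}{d\tau}=\frac{b^2-\Delta b}{c^2},\qquad
\theta':=\frac{d\theta}{d\tau}=\frac{b\,(2b-\Delta(1+b^2))}{c^4}.
\end{equation}
We shall use two known facts.

\medskip\noindent
{\bf (A)} Give row $k$ of $R$ the weights $(1,e^{\tau_k},c(\tau_k))$, with complex $\tau_k$ near $\tau$. By the Yang--Baxter equation, the partition function is symmetric in $\tau_1,\dots,\tau_N$; see \cite[Ch.~9]{Bax} and \cite[\S2]{GN}.

\medskip\noindent
{\bf (B)} (Bleher and Fokin \cite{BF}) For the weights $\sin(\gamma-t),\sin(\gamma+t),\sin2\gamma$, with $|t|<\gamma<\pi/2$, the partition function of the domain-wall square satisfies
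$$\lim_{N\to\infty}(Z^{\rm DW}_N)^{1/N^2}=\frac{\pi\sin(\gamma-t)\sin(\gamma+t)}{2\gamma\cos(\pi t/2\gamma)}.$$

Let $\nu_k\le 2k-1$ denote the number of $c$-vertices in row $k$.

\begin{lemma}\label{corners}
If $\Delta<1$, there is $\ep=\ep(a,b,c,\kappa)>0$ such that $\BP(\sum_{k\le N}\nu_k\ge\ep N^2)\to1$.
\end{lemma}

\begin{proof}
Reflecting in a vertical axis and complementing the horizontal edges exchanges $a$ and $b$. So we may assume $b\le a=1$.

For $|\Delta|<1$, divide the limit in (B) by the larger of the first two weights. With $y=\gamma-|t|$ and $y'=\pi y/2\gamma\in(y,\pi/2]$, the result is $\frac{\sin y}{y}\big/\frac{\sin y'}{y'}>1$. Hence, in our normalization, $Z_N^{\rm DW}\ge e^{\delta N^2}$ for some $\delta>0$ and large $N$. Since $Z_N^{\rm DW}$ increases with $c$, this holds for all $\Delta<1$.

Now condition on $\bx^{(N)}=\la$. Inserting columns without occupied vertical edges into configurations of the square shows that the partition function of $R$ is at least $b^{\ell(\la)}e^{\delta N^2}$. By (\ref{bcount}), every configuration has at least $\ell(\la)$ vertices of type $b$. A configuration is also determined by the positions of its $c$-vertices. So those with fewer than $\ep N^2$ such vertices have total weight at most
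$$b^{\ell(\la)}\max(1,c)^{\ep N^2}\sum_{j\le\ep N^2}\binom{LN}{j}\le b^{\ell(\la)}e^{\delta N^2/2},$$
provided $\ep$ is small.
\end{proof}

Let $\bar x_n$ be the average of the dots on line $n$, and put
$$s_n^2=\frac1{n^2N}\sum_i(x^{(n)}_i-\bar x_n)^2 .$$

\begin{lemma}\label{second}
For all positive weights and all $n\le N$, we have $\BE\,s_n^2\le C$.
\end{lemma}

\begin{proof}
Let $q(x,k)$ equal $0$, $1$ or $\theta$, according as the vertex $(x,k)$ has type $a$, $b$ or $c$. Put
$$Q_k=\sum_xq(x,k),\qquad A_k=\sum_xx\,q(x,k).$$
Taking second derivatives in (A) shows that $\BE\,Q_kQ_l$ is the same for all $k\ne l$, and that $\BE(Q_k^2+\theta'\nu_k)$ is the same for all $k$. With $v=\BE\,Q_1^2-\BE\,Q_1Q_2$, it follows that
\begin{equation}\label{v}
\BE(Q_k-Q_{k+1})^2=2v+O(N).
\end{equation}

\noindent{\bf (i) A conservation law.} Condition on lines $k-1$ and $k+1$. The total weight of rows $k$ and $k+1$ is the entry $(11,00)$ of a product $T_1\cdots T_L$ of $4\times4$ matrices, one for each column. The indices are the states of the two horizontal edges, the lower one first. The matrix $T_x$ depends on the states of the vertical edges below and above the two rows. Its non-zero entries, and the corresponding values of $d_x=q(x,k)-q(x,k+1)$, are
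$$\begin{array}{l|ccccc}
\mbox{below }0,\mbox{ above }0&(00,00)&(11,11)&(10,10)&(01,01)&(10,01)\\ \hline
T&1&b^2&b&b&c^2\\
d&0&0&1&-1&0
\end{array}$$
$$\begin{array}{l|cccc}
\mbox{below }0,\mbox{ above }1&(11,10)&(11,01)&(10,00)&(01,00)\\ \hline
T&bc&c&bc&c\\
d&1-\theta&\theta&\theta-1&-\theta
\end{array}$$
The two other cases follow by exchanging $0$ and $1$ on all edges.

Let $\dot T$ be $T$ with each entry multiplied by $d$. Let $h$ be the matrix whose only non-zero entries are
$$h(10,01)=h(01,10)=b/c^2,\qquad h(10,10)=h(01,01)=-\Delta b/c^2 .$$
From the tables one checks that
\begin{equation}\label{suth}
\dot T=Th-hT,\qquad |h\dot T-\dot Th-hT-Th|\le CT\quad\mbox{entrywise}.
\end{equation}
The first relation is Sutherland's \cite{Su}. For the second, it suffices to examine the entries which conserve the number of paths and where $T$ vanishes. Up to exchanging $0$ and $1$, the only one is $(01,10)$ in the first case. There $h\dot T-\dot Th$ and $hT+Th$ both equal $2b^2/c^2$.

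Let $j_x$ be the entry $(11,00)$ of $T_1\cdots T_x\,h\,T_{x+1}\cdots T_L$, divided by the total weight, so that $j_0=j_L=0$. Write $\BE'$ for the conditional expectation. The first relation in (\ref{suth}) gives $\BE'd_x=j_x-j_{x-1}$, whence
$$\BE'(A_{k+1}-A_k)=\sum_xj_x .$$
In $\BE'(d_x\sum_{y\ne x}d_y)$ the sums over $y<x$ and $y>x$ telescope, leaving $h\dot T_x-\dot T_xh$ in the place of $T_x$. By the second relation, this expectation is $j_{x-1}+j_x+O(1)$. Thus
$$\BE'(Q_k-Q_{k+1})^2=2\sum_xj_x+O(N).$$
With (\ref{v}) we obtain $\BE(A_{k+1}-A_k)=v+O(N)$. Summing over $k<N$ and using $A_k=O(N^2)$ gives $v=O(N)$. Consequently, for all $k,l$,
\begin{equation}\label{AQ}
\BE A_k=\BE A_1+O(kN),\qquad \BE\,Q_kQ_l=\BE\,Q_1^2+O(N).
\end{equation}

\noindent{\bf (ii) Back to the dots.} Put $p_r^{(k)}=\sum_i(x_i^{(k)})^r$, and let $\eta(x,k)$ be the state of the edge to the left of $(x,k)$. Then
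$$\sum_x\eta(x,k)=p_1^{(k)}-p_1^{(k-1)},\qquad\sum_x(2x-1)\eta(x,k)=p_2^{(k)}-p_2^{(k-1)} .$$
Moreover $q=\eta$ except at fewer than $2k$ vertices of row $k$. Therefore
$$p_1^{(n)}=\sum_{k\le n}Q_k+O(n^2),\qquad p_2^{(n)}=2\sum_{k\le n}A_k+O(n^2N),$$
and $2A_1=Q_1^2+O(N)$. By (\ref{AQ}), both $\BE\,p_2^{(n)}$ and $\BE(p_1^{(n)})^2/n$ equal $n\,\BE\,Q_1^2+O(n^2N)$. Their difference is $n^2N\,\BE\,s_n^2$.
\end{proof}

\section{Lattice points and volumes of interlacing polytopes}

We now compare the weighted monotone triangles having a given top line $\la=(\la_1>\dots>\la_n)$ with the uniform arrays of Proposition \ref{Bar}. Put $W=\la_1-\la_n$.

Given $g\ge16n$, {\em mark} some of the gaps $[\la_{j+1},\la_j]$ of length at least $g$. The marked gaps divide $\la$ into clusters. Let $\la^+$ and $\la^-$ be obtained by replacing each $\la_i$ by the largest and by the smallest point of its cluster, respectively. The entry $x_i^{(k)}$ always lies in $[\la_{i+n-k},\la_i]$. Call it {\em free} if this interval contains a marked gap, and let $M$ be the number of free entries.

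\begin{lemma}\label{compare}
Put $r=g/4n$ and $\delta=2W/\sqrt r$. For every increasing Borel set $E$ of real arrays,
$$\BP(x\in E\mid\bx^{(n)}=\la)\le e^{CM/\sqrt r}\;\BP(Y^{\la^+}+\delta\in E).$$
For decreasing sets the same holds with $Y^{\la^-}-\delta$.
\end{lemma}

\begin{proof}
We may assume $M>0$. Condition also on the entries which are not free. The inequalities (\ref{inter}) then define a polytope $P\subset\BR^M$ for the free entries.

\medskip\noindent{\bf (i) $P$ contains a large cube.} For a free entry, let $j$ be the first marked index with $j\ge i$, and put
$$z_i^{(k)}=\la_{j+1}+\frac{g\,(n+k-2i)}{2n}.$$
This point lies in the $j$th gap, at distance at least $2r$ from its ends. The number $k-2i$ increases by one along each inequality (\ref{inter}), and a neighbour which is not free lies outside the gap, on the correct side. So every inequality involving a free entry holds at $z$ with margin $2r$, and $z+[-r,r]^M\subset P$. Put $\ep=r^{-1/2}\le1/2$. By convexity,
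\begin{equation}\label{cube}
(1-\ep)y+\ep z+[-\sqrt r,\sqrt r]^M\subset P\qquad\mbox{for all }y\in P.
\end{equation}

\noindent{\bf (ii) Counting lattice points.} Call a free entry {\em tied} if it equals one of its two neighbours on the next line. The neighbours of a free entry on the previous line are free. Hence, up to a constant factor, the weight $w(x)$ of a lattice point of $P$ is $1$ if no entry is tied. It is at most $B^s$ if $s$ entries are tied, where $B=\max(1,b^2/c^2,1/c^2)$.

By (\ref{cube}), rounding a point of $(1-\ep)P+\ep z$ gives a lattice point of $P$ without ties. Therefore
\begin{equation}\label{low}
\sum_xw(x)\ge(1-\ep)^M\,\Vol(P).
\end{equation}

Next fix $s$ free entries, and for each of them the neighbour to which it is tied. A lattice point $x$ with these ties is determined by its other $M-s$ coordinates. Attach to it the open box centred at $(1-\ep)x+\ep z$, with side $1-\ep$ in those $M-s$ directions and side $\sqrt r$ in the $s$ tied directions. These boxes are disjoint, and they lie in $P$ by (\ref{cube}). Each is within $\ep W+\sqrt r\le\delta$ of its point $x$ in every coordinate. Summing over the choices of ties gives
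\begin{equation}\label{up}
\sum_{x\in E}w(x)\le(1-\ep)^{-M}\Bigl(1+\frac{2B}{\sqrt r}\Bigr)^M\Vol\{y\in P:\ y+\delta\in E\}.
\end{equation}

\noindent{\bf (iii) Raising the fixed entries.} The uniform measure on $P$ increases stochastically with the fixed entries. Indeed, resampling one free entry uniformly in its allowed interval preserves the order between two arrays, if the same uniform variable is used for both. Raise each fixed entry to the top of its cluster. By Proposition \ref{Bar}, the resulting uniform array is $Y^{\la^+}$. Dividing (\ref{up}) by (\ref{low}) now gives the claim. Decreasing sets are handled in the same way.
\end{proof}

Marking all gaps in (\ref{low}) and (\ref{up}) gives:

\begin{corollary}\label{vol}
For fixed $k$, we have $\VV_k(\bx)=(1+o(1))\Delta_k(\bx)/\prod_{j<k}j!$, uniformly as the smallest gap of $\bx$ tends to infinity.
\end{corollary}

\section{Expressing the limit as a mixture of GUE-minor processes}

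The arguments of this section hold for all positive weights. That the Gibbs property should lead to GUE once outlying dots are excluded goes back to \cite{OV,OR}; see also \cite{Gor}. Put
$$\rho=\lfloor N^{1/100}\rfloor,\qquad W_n=x_1^{(n)}-x_n^{(n)},\qquad w_n=\frac{W_n}{n\sqrt N}.$$

\begin{lemma}\label{outlier}
For $n=\rho^5$, we have $w_n\to0$ in probability.
\end{lemma}

\begin{proof}
Let $n=\rho^j$ with $6\le j\le60$, and let $k=n/\rho$. We claim that, with probability tending to one,
\begin{equation}\label{rec}
w_k\le Cw_n+2(s_n+1)/\rho .
\end{equation}
Since $w_{\rho^{60}}\le\kappa\sqrt N/\rho^{60}\to0$, the lemma follows from Lemma \ref{second} and $55$ applications of (\ref{rec}).

Condition on $\bx^{(n)}=\la$ and take $g=n\sqrt N/\rho^6$, so that $\sqrt r\ge\rho^{22}/2$. Let $J$ be the largest index $J\le\rho^4$ with $\la_J-\la_{J+1}\ge g$, and let $J=0$ if there is none. By the definition of $s_n$,
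\begin{equation}\label{floor}
\la_{J+1}\le\la_{\rho^4+1}+\rho^4g\le\bar x_n+(s_n+1)\,n\sqrt N/\rho^2 .
\end{equation}
If $J=0$, this already bounds $x_1^{(k)}$. Otherwise mark only the $J$th gap, so that $M\le\rho^4n$. The largest point on line $k$ of $Y^{\la^+}$ is then
$$\la_{J+1}+(\la_1-\la_{J+1})\,\|U_{k\times J}\|^2,$$
where $U_{k\times J}$ is a corner of a Haar unitary matrix of size $n$.

The first $k$ rows of $U$ have the law of $(GG^*)^{-1/2}G$, with $G$ a $k\times n$ standard complex Gaussian matrix. Since $J\le k=o(n)$, the usual bounds on Gaussian singular values \cite[Ch.~4]{Ver} give $\|G_{k\times J}\|^2\le Ck$ and $GG^*\ge n/2$, except with probability $Ce^{-k}$. So $\|U_{k\times J}\|^2\le C/\rho$, with the same exception.

We have $M/\sqrt r=o(k)$ and $\delta\le W_n/\rho$. Lemma \ref{compare} therefore shows that
$$x_1^{(k)}\le\la_{J+1}+CW_n/\rho,$$
except with probability $Ce^{-k/2}$. Combining this with (\ref{floor}), and with the symmetric lower bound for $x_k^{(k)}$, gives (\ref{rec}).
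\end{proof}

\begin{proposition}\label{mixture}
Let $n=\rho^5$, $\hat m=\bar x_n$ and $\hat\sg=s_n$. For $\varphi$ as in Theorem \ref{main},
$$\BE\Bigl[\varphi\Bigl(\frac{x-\hat m}{\sqrt N}\Bigr)\Bigm|\bx^{(n)}\Bigr]-\BE_\xi\,\varphi(\hat\sg\xi)\longrightarrow0\quad\mbox{in probability}.$$
\end{proposition}

\begin{proof}
By Lemmas \ref{second} and \ref{outlier}, it suffices to consider non-random top lines $\la$ along which $w_n\to0$ and $s_n\to\sg<\infty$. The numbers $\alpha_i=(\la_i-\hat m)/(n\sqrt N)$ then satisfy
$$\sum\alpha_i=0,\qquad\sum\alpha_i^2\to\sg^2,\qquad\max|\alpha_i|\to0 .$$
For fixed $k$, the corner of $U\,{\rm diag}(\la-\hat m)\,U^*/\sqrt N$ has the law of
$$(GG^*/n)^{-1/2}\;G\,{\rm diag}(\alpha)\,G^*\;(GG^*/n)^{-1/2}.$$
The outer factors tend to the identity. By Lindeberg's theorem, the middle one tends to $\sg$ times a GUE matrix. Hence $(Y^\la-\hat m)/\sqrt N\to\sg\xi$.

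Now mark all gaps of length at least $g=N^{2/5}$. Since $n\le N^{1/20}$, we have $M/\sqrt r\le n^2/\sqrt r\to0$ and $\delta=o(\sqrt N)$. Also $|\la_i^\pm-\la_i|\le ng=o(\sqrt N)$, so by Weyl's inequality $Y^{\la^\pm}$ and $Y^\la$ differ by $o(\sqrt N)$. Apply Lemma \ref{compare} to upper orthants and to their complements. It shows that the joint distribution functions of $(x-\hat m)/\sqrt N$ have the same limit as those of $(Y^\la-\hat m)/\sqrt N$.
\end{proof}

It remains to show that $\hat m$ and $\hat\sg$ are asymptotically not random. This depends on the outer factor.

\section{A Fay inequality for the outer factor}

Fix $2\le k<N$. Take pairwise disjoint intervals $J_1,\dots,J_{k-2}$ and $I_1<I_2<I_3<I_4$. Let $D_{ij}$ be the sum of $D_k(\bx)$ over those $\bx$ having one dot in each of $J_1,\dots,J_{k-2},I_i,I_j$.

If the intervals are points and $D_k$ is a determinant $\det(f_i(x_j))$, as are the boundary factors in \cite{AvM}, then the three-term Fay (or Pl\"ucker) identity $D_{13}D_{24}=D_{12}D_{34}+D_{14}D_{23}$ holds. Here is what survives of it.\begin{proposition}\label{fay}
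Under the hypotheses of Theorem \ref{main},
\begin{equation}\label{Fay}
\sqrt{D_{12}D_{34}}\le\sqrt{D_{13}D_{24}}+\sqrt{D_{14}D_{23}} .
\end{equation}
\end{proposition}

For networks with four legs and arrow-reversal symmetry, the preservation of such triangle inequalities is due to Cai, Liu and Lu \cite{CLL}. Boundary conditions break that symmetry, and we use stable polynomials instead. Their use for counting orientations is surveyed in \cite{CS}.

A polynomial is {\em stable} if it vanishes identically or has no zero with all variables in the open upper half-plane. We need two facts from \cite{COSW}. First, stability is preserved by products, by differentiation, by setting a variable to $0$, by multiplying a variable by a positive number, and by identifying variables. Second, a quadratic form with non-negative coefficients is stable if and only if its matrix has at most one positive eigenvalue.

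\begin{proof}
{\bf Case 1: $-1\le\Delta<1$}, so that $|a-b|<c\le a+b$. Orient occupied edges up or right, and empty edges down or left. At each vertex, attach a variable to each incoming arrow. The six states have the generating function
$$a(z_Wz_S+z_Ez_N)+b(z_Wz_N+z_Ez_S)+c(z_Wz_E+z_Sz_N).$$
Its Hessian has the eigenvalues
$$a+b+c,\qquad a-b-c,\qquad b-a-c,\qquad c-a-b .$$
Only the first is positive, so the form is stable.

Multiply these forms, in separate variables, over the vertices entering $Z_k^{\rm out}$. An inner edge carries two variables, exactly one of which must occur. This is imposed by identifying them and differentiating at $0$. A prescribed boundary arrow is imposed by setting its variable to $0$, or by differentiating at $0$. What is left is
$$\sum_\bx Z_k^{\rm out}(\bx)\prod_iz_{x_i},$$
which is therefore stable.

For $x$ in one of our intervals $I$, substitute $z_x=b^xy_I$. Put $z_x=0$ elsewhere, and differentiate once at $0$ in each $y_{J_l}$. We obtain a stable quadratic form in $y_{I_1},\dots,y_{I_4}$. Up to a positive constant, its matrix has off-diagonal entries $D_{ij}$ and a non-negative diagonal. Deleting the diagonal cannot raise any eigenvalue. The resulting matrix has trace zero and at most one positive eigenvalue, so its determinant is at most $0$.

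With $\alpha,\beta,\gamma$ the three square roots in (\ref{Fay}), that determinant equals
$$-(\alpha+\beta+\gamma)(-\alpha+\beta+\gamma)(\alpha-\beta+\gamma)(\alpha+\beta-\gamma).$$
It would be positive if $\alpha>\beta+\gamma$. This proves (\ref{Fay}).

\medskip\noindent
{\bf Case 2: $\Delta<-1$.} Use the height function on the faces, which increases by one across a path from left to right. Since $c\ge\max(a,b)$, the weights satisfy the FKG lattice condition; see \cite[\S13.4]{LT}. The factor $b^{\sum x_i}$ does not affect this, because $\sum x_i$ is linear in the heights. By the theorem of Ahlswede and Daykin \cite{AD}, the total weights of any two families of height functions satisfy
$$w({\cal A})\,w({\cal B})\le w({\cal A}\wedge{\cal B})\,w({\cal A}\vee{\cal B}).$$

Let ${\cal H}_{ij}$ be the family counted by $D_{ij}$. It is defined by prescribing the heights along the boundary of $\Omega$, and along line $k$ outside the intervals. The prescribed values for ${\cal H}_{12}$ exceed those for ${\cal H}_{34}$ by $0,1,2,1,0$ on the five parts of the line separated by $I_1,\dots,I_4$. They agree along the boundary of $\Omega$. Hence
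$${\cal H}_{12}\wedge({\cal H}_{34}+1)\subset{\cal H}_{13},\qquad{\cal H}_{12}\vee({\cal H}_{34}+1)\subset{\cal H}_{24}+1 .$$
Thus $D_{12}D_{34}\le D_{13}D_{24}$, which implies (\ref{Fay}).
\end{proof}

\section{Proof of the main Theorem \ref{main}}

\noindent{\em Proof of part (i):} Let $m_N$ be a median of $x_1^{(1)}$, and $\sg_N$ a median of $\hat\sg$. Lemma \ref{second} gives $\sg_N\le C$. We use (\ref{Fay}) in the form
\begin{equation}\label{Fay2}
D_{12}D_{34}\le2(D_{13}D_{24}+D_{14}D_{23}).
\end{equation}

\noindent{\bf Step 1: tightness.} We have $\VV_2(x,y)=|x-y|-1+(1+b^2)/c^2$, which is comparable to $|x-y|$. For integers $y_1<y_2<y_3<y_4$, let $\pi_{ij}$ be the probability that the dots on line $2$ are $y_i$ and $y_j$. By (\ref{fact}) and (\ref{Fay2}),
$$\pi_{12}\pi_{34}\le C\,\frac{(y_2-y_1)(y_4-y_3)}{(y_3-y_2)^2}\,(\pi_{13}\pi_{24}+\pi_{14}\pi_{23}).$$
Let $\{X_1<X_2\}$ and $\{X_3<X_4\}$ be independent copies of line $2$. Summing the last inequality gives, for every $\ep>0$,
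\begin{equation}\label{two}
\BP\bigl(X_2<X_3,\ (X_2-X_1)(X_4-X_3)<\ep(X_3-X_2)^2\bigr)\le C\ep .
\end{equation}
By Lemma \ref{second}, the widths of the two pairs are tight on the scale $\sqrt N$. By (\ref{two}), so is the distance between the pairs. Hence $(x_1^{(1)}-m_N)/\sqrt N$ is tight. By Proposition \ref{mixture}, the pair
$$\bigl((\hat m-m_N)/\sqrt N,\ \hat\sg\bigr)$$
is then tight as well.

Pass to a subsequence along which its law tends to a law $\mu$ on $\BR\times[0,\infty)$. Then $(x-m_N)/\sqrt N$ tends to $m+\sg\xi$, where $(m,\sg)$ has law $\mu$ and is independent of $\xi$. We show that $\mu$ is a point mass.

\medskip\noindent{\bf Step 2: the case $\mu(\sg=0)>0$.} The event in (\ref{two}) is open and invariant under shifts and scaling, so (\ref{two}) holds in the limit. Let $\ep\to0$. Almost surely, if one limiting pair is a double point, then it lies in the closed interval spanned by the other. So some $m_0$ lies almost surely in the interval spanned by $m+\sg\xi^{(2)}$. This forces $\mu=\delta_{(m_0,0)}$.

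From now on we may assume that $\sg>0$ almost surely.

\medskip\noindent{\bf Step 3: the limit of the Fay inequality.} The limiting density on line $k$ is proportional to $\Delta_k(\bx)^2G_k(\bx)$, where
$$G_k(\bx)=\int\sg^{-k^2}\exp\Bigl(-\frac1{2\sg^2}\sum_i(x_i-m)^2\Bigr)\,d\mu(m,\sg).$$
Near a point with distinct coordinates the integrand is bounded uniformly in $(m,\sg)$. So $G_k$ is finite and continuous there.

Apply (\ref{Fay2}) to intervals $m_N+\sqrt N\,I$, with fixed disjoint closed intervals $I$. By (\ref{fact}), $D_{ij}$ is the expectation of $1/\VV_k(\bx^{(k)})$ over the corresponding box. By Corollary \ref{vol} and weak convergence, it tends after a common normalization to the integral of $\Delta_kG_k$ over that box.

Now shrink the intervals to a set $S$ of $k-2$ points and to four further points $y_1<y_2<y_3<y_4$. The Vandermonde factors involving $S$ cancel. With $G_{ij}=G_k(S,y_i,y_j)$, we get
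\begin{equation}\label{G}
(y_2-y_1)(y_4-y_3)\,G_{12}G_{34}\le2(y_4-y_1)^2\,(G_{13}G_{24}+G_{14}G_{23}).
\end{equation}
The constant does not depend on $k$.

\medskip\noindent{\bf Step 4: $\sg$ is not random.} Let $\Sigma$ be the support of $\sg$ in $(0,\infty)$, and define the convex function
$$\Phi(u)=\sup_{\sg\in\Sigma}\Bigl(-\log\sg-\frac u{2\sg^2}\Bigr),\qquad u>0 .$$
Consider $k$-tuples $\bx$, with $k\to\infty$, such that $\sum x_i=O(k)$ and $k^{-2}\sum x_i^2\to u$. Then
\begin{equation}\label{laplace}
k^{-2}\log G_k(\bx)\to\Phi(u).
\end{equation}
For the upper bound, use that $\sum(x_i-m)^2\ge\sum x_i^2-(\sum x_i)^2/k$ for every $m$. For the lower bound, restrict the integral to bounded $m$ and to $\sg$ near a given point of $\Sigma$.

Fix $s,t>0$. Let $S$ consist of the point $-k\sqrt s$ and of $k-3$ distinct points of $(-1,0)$. Take
$$(y_1,y_2,y_3,y_4)=(0,\,1,\,k\sqrt t,\,k\sqrt t+1).$$
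As $k\to\infty$, (\ref{G}) and (\ref{laplace}) give
$$\Phi(s)+\Phi(s+2t)\le2\Phi(s+t).$$
So the convex function $\Phi$ is affine. On the other hand, each $\sg\in\Sigma$ attains the supremum at $u=\sg^2$, and thus provides a supporting line of slope $-1/2\sg^2$. Hence $\Sigma$ is a single point.

\medskip\noindent{\bf Step 5: $m$ is not random.} We now have
$$G_2(x,y)=\sg^{-4}e^{-(x^2+y^2)/2\sg^2}F(x+y),\qquad F(t)=\int e^{(tm-m^2)/\sg^2}d\mu .$$
Take $k=2$ and $(y_1,y_2,y_3,y_4)=(-t-1,-t,t,t+1)$ in (\ref{G}). The Gaussian factors cancel, and
$$F(-2t-1)F(2t+1)\le8(t+1)^2\bigl(F(-1)F(1)+F(0)^2\bigr).$$
If the support of $m$ contained two points, the left side would grow exponentially as $t\to\infty$. So $\mu$ is a point mass.

\medskip
In all cases, the choice of the medians gives $m=0$ and $\sg_N\to\sg$ along our subsequence. Every subsequence has a further subsequence of this kind. Therefore $(\hat m-m_N)/\sqrt N\to0$ and $\hat\sg-\sg_N\to0$ in probability.

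Proposition \ref{mixture} now gives (\ref{conv}) conditionally on line $\rho^5$. By the Gibbs property, it also holds conditionally on everything beyond that line. Averaging gives both assertions of (i).\qed

\noindent{\em Proof of part (ii):} By (\ref{theta}), the hypothesis says that $\theta'>0$. For small real $\omega$, put
$$\zeta=\Bigl|\frac{c(\tau+{\rm i}\omega)}{c(\tau)}\Bigr|=\exp\bigl(-\tfrac12\theta'\omega^2+O(\omega^4)\bigr)\le1 .$$
Replacing $\tau$ by $\tau+{\rm i}\omega$ in row $k$ multiplies the weight of a configuration by a number of modulus $\zeta^{\nu_k}$. The first row has $x_1^{(1)}-1$ vertices of type $b$ and one of type $c$. So the symmetry (A) gives
$$\bigl|\BE\,e^{{\rm i}\omega x_1^{(1)}}\bigr|\le\frac1N\sum_{k\le N}\BE\,\zeta^{\nu_k-1}.$$
By Lemma \ref{corners} and the bound $\nu_k\le2N$, with probability tending to one at least $\ep N/4$ rows have $\nu_k\ge\ep N/2$. Take $\omega=N^{-1/2}$. By part (i),
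$$e^{-\sg_N^2/2}\le1-\frac\ep4\bigl(1-e^{-\theta'\ep/4}\bigr)+o(1).$$
This bounds $\sg_N$ from below.\qed

\noindent{\em Proof of Corollary \ref{cor}:} Take $\Omega=R$ with the prescribed line on top, and the weights $a=b=1$, $c=\sqrt t$. Then $\Delta=1-t/2<1=2ab/(a^2+b^2)$. By Section 2, a triangle has weight proportional to $t^{-e_1-e_2}$, which is the weight in the statement up to a constant. Both parts of Theorem \ref{main} apply.\qed

\end{document}
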